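\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{\bf Random rhombus tilings of the plane\\ with maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The random tiling model of quasicrystals rests on the hypothesis that entropy
favours symmetry. We describe the homogeneous states of planar rhombus tilings
by convex sets, and prove that their entropy exists and does not decrease under
Steiner symmetrization. Hence circular symmetry maximizes the entropy per tile,
among all phason strains and all numbers of edge directions. For the
Ammann--Beenker and Penrose rhombi in their ideal proportions, no uniform
phason strain increases the entropy. We also obtain a variational principle in
every codimension, and show that Knuth's growth constant for pseudoline
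arrangements exists and equals the entropy at circular symmetry.
\end{abstract}

\section{Introduction}

A basic problem in the theory of quasicrystals is to explain what selects their
non-crystallographic symmetry. The random tiling model (Henley~(1999))
attributes it to entropy. A rhombus tiling with $n$ edge directions lifts to a
surface in $\mathbb R^n$, and the deviation of its mean slope from the
symmetric slope is called phason strain. The \emph{first random tiling
hypothesis} asserts that the entropy is maximal at zero strain. Henley's
predictions on diffraction start from this assertion. So does their treatment
by Richard~(2003), who proved that a sufficiently well-behaved averaged
distribution in internal space yields pure point diffraction. At non-zero
strain, the width of that distribution grows linearly with the system size.

For $n=3$, the entropy is known explicitly, and a variational principle
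describes the effect of the boundary (Cohn, Kenyon and Propp~(2001); see also
Destainville~(1998)). For scalar height functions there is a general theory
(Sheffield~(2005)). The Ammann--Beenker and Penrose rhombi have $n=4$ and
$n=5$, where no exact solution is known and the monotonicity behind that theory
is missing. Richard et al.~(1998) proved a version of the first hypothesis for
the entropy as a function of tile densities. Symmetric densities can, however,
be produced by mixing differently strained states, so this does not compare one
uniform strain with another.

The limit $n\to\infty$ was studied by Destainville et al.~(2005) and Widom et
al.~(2005), using mean-field theory and simulation. They argued that the
entropy per tile has a limit, near $0.568$, which is the same for free and for
fixed boundaries. A closely related problem goes back to Knuth~(1992). Let
$A_N$ be the number of rhombus tilings of the regular $2N$-gon with unit sides.
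It also counts simple marked arrangements of $N$ pseudolines, and primitive
sorting networks up to commutation. For large $N$, the ratio $N^{-2}\log_2A_N$
lies between $0.2721$ (Cort\'es K\"uhnast et al.~(2024)) and $0.6571$ (Felsner
and Valtr~(2011)). To our knowledge, it has not been shown to converge.

In this paper, we show that these questions are governed by a concavity
property of the entropy. We encode a homogeneous state by a centrally symmetric
convex polygon $K$. Its entropy per tile $s(K)$ exists and extends continuously
to all centrally symmetric convex sets with interior points. Our main
inequality states that $s$ does not decrease under Steiner symmetrization.
It follows that
\[
s(K)\le s_\infty:=s(\mbox{disc})\quad\mbox{for every }K,
\qquad\mbox{and we deduce}\qquad
\lim_{N\to\infty}\frac{\log A_N}{\binom N2}=s_\infty .
\]
The entropies of $2n$-fold symmetric tilings, with flat or with polygonal
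boundary, converge to the same constant. For each fixed $n\ge4$, we prove the
first hypothesis for those uniform $2\times2$ phason strains which preserve the
proportions of the tile shapes. We do not prove Henley's predictions on the
size of fluctuations, so the existence of the averaged distribution is not
settled here.

Several ingredients are borrowed. The uncrossing step in Lemma~\ref{moves} is
the exchange property of reduced words (Bj\"orner and Brenti~(2005)). Layering
two states is the classical argument for rank-one convexity (Morrey~(1952)).
Great circles are suggested by the theory of random sorting networks (Angel et
al.~(2007), Dauvergne~(2022)), which concerns a different measure. The main new
observation is that layering a state with its mirror image, after suitably
splitting its families of lines, produces the Steiner symmetral.

Section~2 collects terminology and counting estimates. In Section~3, we
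construct the entropy and prove the symmetrization inequality and the
variational principle. Section~4 contains the applications and ends with open
questions.

\section{Counting tilings with fixed boundary}

We write $|A|$ for the area of $A\subset\mathbb R^2$, and $B_R$ for the closed
disc of radius $R$ about $0$.

A \emph{diagram} $M$ consists of $2N$ distinct points on the boundary of a
closed topological disc, grouped into $N$ pairs called \emph{chords}. Two
chords \emph{cross} if their ends alternate along the boundary. Let $\ell(M)$
be the number of crossing pairs. A \emph{filling} of $M$ joins the ends of each
chord by a simple arc through the interior, such that two arcs meet at most
once, they cross where they meet, and no three have a common point. Two arcs
then meet exactly when their chords cross. We identify isotopic fillings. Thus
a filling is determined by the order in which each arc meets the others. Let
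$Z(M)$ be the number of fillings.

In a rhombus tiling of a polygon, join the midpoints of opposite edges of every
tile. The resulting \emph{de Bruijn lines} fill a diagram $M$ which depends
only on the polygon. This is a bijection between tilings and fillings, and
$\ell(M)$ is the number of tiles (de Bruijn~(1981), Kenyon~(1993),
Elnitsky~(1997)).

A smaller closed disc, in general position with respect to a filling,
\emph{cuts out} a diagram, with one chord for each component of an arc in that
disc. General position can always be achieved by a small perturbation, and we
assume it without further mention.

\begin{lemma}\label{glue}
If disjoint discs cut out diagrams $M_1,\dots,M_p$ from a filling of $M$, then
$Z(M)\ge\prod_jZ(M_j)$.
\end{lemma}

\begin{proof}
Replace the part in the $j$th disc by any filling of $M_j$. Two components in
that disc meet after the replacement exactly when they did before, so we again
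have a filling of $M$. The orders of the crossings along its arcs determine
the fillings that were inserted.
\end{proof}

A \emph{move} interchanges two neighbouring ends of different chords. It
changes $\ell$ by one. The next lemma says that few moves have little effect on
$Z$.

\begin{lemma}\label{moves}
Let $M$ have $N$ chords, and let $M'$ arise from it by $\delta\ge1$ moves.
Then, with an absolute constant $C$,
\[
|\log Z(M)-\log Z(M')|\le C\delta\log(2+N^2/\delta).
\]
\end{lemma}

\begin{proof}
Fix the sequence of moves and carry a filling $F$ of $M$ along it. If the two
chords involved in a move do not cross, insert a crossing next to the boundary.
If they do cross, exchange the parts of their arcs between the crossing and the
two neighbouring ends, and pull the arcs apart at the crossing. Mark this place
by a short \emph{bridge} joining the two arcs. In both cases we obtain simple
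arcs for the new diagram, whose total number of crossings equals the new value
of $\ell$. Since each crossing pair of chords needs a crossing, they form a
filling.

We end with a filling $F'$ of $M'$ and $k\le\delta$ disjoint bridges, each
inside a face of $F'$. Which moves are of which kind, and hence $k$, does not
depend on $F$. Contracting the bridges to crossings gives $F$, surrounded by a
fixed pattern of inserted crossings. These can be peeled off in reverse order.
So $F'$ and the bridges determine $F$.

The crossings divide the arcs of $F'$ into at most $N^2$ edges. The $2k$ ends
of the bridges can be distributed among these in at most $\binom{N^2+2k}{2k}$
ways, and each end lies on one of two sides. Every face is a disc, in which the
ends are paired without crossings. By the Catalan bound there are at most $4^k$
pairings altogether. Hence
\[
Z(M)\le\binom{N^2+2\delta}{2\delta}\,16^\delta\,Z(M').
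\]
The same holds with $M$ and $M'$ interchanged, and the claim follows.
\end{proof}

A chord whose two ends are neighbours can be dropped without changing $Z$ or
$\ell$. Any chord can therefore be removed at the price of at most $2N$ moves.
In particular, $\log Z(M)=O(N^2)$.

Let $\Omega\subset\mathbb R^2$ be compact and convex, with interior points. We
regard chords as elements of the compact space of unordered pairs of points of
$\partial\Omega$, which includes the diagonal. Let $R\to\infty$ along some
sequence, and let $M_R$ be diagrams on $\partial\Omega$. We say that $M_R$ has
\emph{shape} $m$ if every subsequence has a further subsequence along which
$R^{-1}\sum_{c\in M_R}\delta_c$ converges weakly to a finite measure that
agrees with $m$ off the diagonal, and whose distribution of ends has no atoms.
Diagrams on a translate of $R\Omega$ are transferred to $\Omega$ by rescaling.

\begin{lemma}\label{shape}
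If $M_R$ and $M_R'$ have the same shape, then
\[
\log Z(M_R)-\log Z(M'_R)=o(R^2),\qquad \ell(M_R)-\ell(M'_R)=o(R^2).
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which both measures converge. Both diagrams have
$O(R)$ chords. Given $\varepsilon>0$, divide $\partial\Omega$ into finitely many
intervals, each containing at most $\varepsilon R$ ends of either diagram for
large $R$. Remove all chords with both ends in one interval. This takes
$O(\varepsilon R^2)$ moves. For any two distinct intervals, the numbers of
chords joining them in the two diagrams differ by $o(R)$. Remove the surplus,
using $o(R^2)$ moves. The remaining diagrams differ by permutations of the ends
within each interval, hence by $O(\varepsilon R^2)$ moves. Apply
Lemma~\ref{moves} and let $\varepsilon\to0$.
\end{proof}

We shall need two results on convexity. The \emph{Steiner symmetral} of a
compact convex set in the vertical direction is obtained by sliding each
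vertical section until its midpoint lies on the horizontal axis. Other
directions are treated likewise. The operation preserves area, convexity and
central symmetry. On sets with interior points, it is continuous in the
Hausdorff metric.

\begin{theorem}[Rounding {\rm (Schneider (2014), Sec.~10.3)}]\label{round}
Let $K\subset\mathbb R^2$ be compact and convex, with interior points. Some
sequence of sets, each obtained from $K$ by finitely many Steiner
symmetrizations, converges to a disc of area $|K|$.\qed
\end{theorem}

A function of matrices is \emph{rank-one convex} if it is convex on every
segment whose endpoints differ by a matrix of rank one.

\begin{theorem}[Convexity at the origin {\rm (Kirchheim and Kristensen
(2016))}]\label{KK}
Let $f:\mathbb R^{2\times2}\to\mathbb R$ be rank-one convex, with
$f(tE)=tf(E)$ for $t\ge0$. Then $f\ge\lambda$ for some linear function
$\lambda$.\qed
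\end{theorem}

\section{Entropy of homogeneous tilings}

By a \emph{body} we mean a centrally symmetric compact convex subset of the
plane, considered up to translation. It may be a segment or a point. A
\emph{zonogon} is a body of the form $K=\sum_i[0,g_i]$, with finitely many
generators $g_i$. These are allowed to be parallel. Zonogons are dense among
bodies.

The \emph{grid} of the generators consists of the lines
\begin{equation}\label{grid}
\det(g_i,x)\in\mathbb Z+\gamma_i ,
\end{equation}
with generic offsets $\gamma_i$. The $i$th family is parallel to $g_i$ and has
density $|g_i|$. The number of crossings per unit area is
$\sum_{i<j}|\det(g_i,g_j)|=|K|$. The dual of a grid is a rhombus tiling of
cut-and-project type. The regular $2n$-gon gives the unstrained tilings with $n$
edge directions, and its non-affine deformations give phason strain.

Let $m_K$ be the translation invariant measure on lines obtained by averaging
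the grid over its offsets. Its distribution of directions is that of the
tangents to $\partial K$, weighted by half the arc length. This description
defines $m_K$ for every body, and $m_K$ depends continuously on $K$ by the weak
continuity of area measures (Schneider~(2014), Sec.~4.2). We also write $m_K$
for the induced measure on the chords of $\Omega$.

\begin{theorem}[Entropy density]\label{entropy}
There is a continuous function $S\ge0$ on the set of bodies such that, for every
$\Omega$ and all diagrams $M_R$ of shape $m_K$,
\begin{equation}\label{limits}
R^{-2}\log Z(M_R)\to|\Omega|\,S(K),\qquad
R^{-2}\ell(M_R)\to|\Omega|\,|K|.
\end{equation}
It satisfies $S(AK)=|\det A|\,S(K)$ for invertible linear maps $A$, and
$S(K)=0$ if $|K|=0$.
\end{theorem}

\begin{proof}
First let $K$ be a zonogon. Let $f(\Omega,R)$ be $\log Z/(R^2|\Omega|)$ for the
diagram which $R\Omega$ cuts out of a grid. It is bounded as $R\to\infty$. These
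diagrams have shape $m_K$, even if the offsets vary with $R$. By
Lemma~\ref{shape}, changing the offsets or translating $R\Omega$ therefore
changes $f$ by $o(1)$, uniformly.

Let $Q$ be the unit square. For fixed $r$, the set $R\Omega$ contains
$(1-o(1))R^2|\Omega|/(r+1)^2$ disjoint translates of $rQ$. Lemma~\ref{glue}
gives
\[
\liminf_{R\to\infty}f(\Omega,R)\ge\limsup_{r\to\infty}f(Q,r).
\]
Thus $f(Q,r)$ has a limit $S$, and $\liminf f(\Omega,R)\ge S$. Next, place
$\Omega$ inside a square $Q'$, and fill $Q'\setminus\Omega$ up to area
$\varepsilon$ by finitely many disjoint squares. Lemma~\ref{glue}, applied in
$RQ'$, gives
\[
S|Q'|\ge|\Omega|\limsup_{R\to\infty}f(\Omega,R)+S\,(|Q'|-|\Omega|-\varepsilon).
\]
Hence $f(\Omega,R)\to S$. The limit of $\ell$ is obtained by counting the
crossings of the grid. By Lemma~\ref{shape}, (\ref{limits}) holds for all
diagrams of shape $m_K$. In particular, $S=S(K)$ does not depend on the choice
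of generators.

Now let zonogons $K_j$ converge to a body $K$. The numbers $S(K_j)$ are bounded.
Pass to a subsequence along which they converge to some $\sigma$. If
$j(R)\to\infty$ slowly enough, the diagrams cut out of grids of $K_{j(R)}$ by
$R\Omega$ have shape $m_K$, and satisfy (\ref{limits}) with $\sigma$ in place of
$S(K)$. By Lemma~\ref{shape}, so do all diagrams of that shape. Therefore
$\sigma$ depends only on $K$. This defines $S(K)$ and proves continuity.

The map $A$ carries a grid of $K$ to a grid of $(\det A)^{-1}AK$ and preserves
numbers of fillings. Applying this to $A$ and to dilations gives the
transformation rule. If $|K|=0$, the grid has no crossings.
\end{proof}

For $|K|>0$, we call $s(K)=S(K)/|K|$ the \emph{entropy per tile}. It is affinely
invariant. All boundaries which are flat to leading order give the same value,
so it is the entropy of the random tiling at the uniform strain described by
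$K$. We write $s_\infty$ for its value at a disc.

We shall apply the theorem to grids whose lines are slightly bent.

\begin{lemma}\label{bent}
Fix $C$ and vectors $g_1,\dots,g_n$, and put $K=\sum_i[0,g_i]$. For
$R\to\infty$, let $H_1,\dots,H_n$ be continuous functions on $B_R$ with
\[
\sup_{x\in B_R}|H_i(x)-H_i(0)-\det(g_i,x)|=o(R).
\]
Suppose that each non-empty level set $\{H_i=j+\frac12\}$, $j\in\mathbb Z$, is
the part in $B_R$ of one polygonal curve, which is the graph of a $C$-Lipschitz
function over some axis. Suppose that these curves fill a diagram $M_R$, and
that every unit disc meets at most $C$ of their segments. Then $M_R$ has shape
$m_K$.
\end{lemma}

\begin{proof}
An interval of length $t$ on $\partial B_R$ contains $O(t+1)$ ends. So the
rescaled measures are bounded, and in every limit the distribution of ends has
no atoms. A single curve contributes $O(1/\eta)$ chords whose ends are at least
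$\eta R$ apart. Any $o(R)$ curves can therefore be neglected off the diagonal.
This disposes of the families with $g_i=0$.

If $g_i\ne0$, each level set lies in a strip of width $o(R)$ about a straight
line. Neglecting $o(R)$ levels, we may assume that the strip meets
$\partial B_R$ in two intervals of length $o(R)$, whose distance is much larger
than their length. The function $H_i-j-\frac12$ has opposite signs on the two
sides of the strip. Hence some component of the level set joins the two
intervals. There is only one: two such pieces of a Lipschitz graph would have
overlapping projections to its axis. All other components have both ends in one
interval, and contribute only to the diagonal. The long chords have the same
limiting distribution as those of the grid (\ref{grid}).
\end{proof}

\begin{lemma}\label{layer}
Let $g_i=(a_i,b_i)$ and $g_i'=(a_i,b_i')$ with $a_i>0$, and suppose that both
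$b_i/a_i$ and $b_i'/a_i$ are non-decreasing in $i$. Let $K$, $K'$ and $K''$ be
generated by the vectors $g_i$, $g_i'$ and $(g_i+g_i')/2$, respectively. Then
\[
S(K'')\ge\tfrac12\bigl(S(K)+S(K')\bigr).
\]
\end{lemma}

\begin{proof}
Divide the plane into vertical strips of width $T>1$. Let $\varphi_i$ be a
continuous function of $x$, with slope $b_i/a_i$ on the even strips and slope
$b_i'/a_i$ on the odd strips. Put
\[
H_i(x,y)=a_i\bigl(y-\varphi_i(x)\bigr)+\gamma_i ,
\]
with generic $\gamma_i$, and consider the curves $H_i\in\mathbb Z+\frac12$. For
$i<j$, the function $\varphi_j-\varphi_i$ is non-decreasing. So any two curves
meet at most once, and they form a filling in $B_R$.

Each $H_i$ is within $O(T)$ of the linear function $\det((g_i+g_i')/2,\cdot)$.
By Lemma~\ref{bent}, the diagram has shape $m_{K''}$ as $R\to\infty$. On each
strip, the curves form a grid of $K$ or of $K'$. The disc $B_R$ contains
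$(\pi/2-o(1))R^2/T^2$ disjoint squares of side $T-1$ in the strips of each kind.
Lemma~\ref{glue} and Theorem~\ref{entropy} give
\[
S(K'')\ge\frac{(T-1)^2}{2T^2}\bigl(S(K)+S(K')-\varepsilon_T\bigr),
\]
where $\varepsilon_T\to0$ as $T\to\infty$, by the uniformity in the offsets.
\end{proof}

\begin{theorem}[Symmetrization inequality]\label{steiner}
Let $K$ be a body with $|K|>0$, and let $K^\sharp$ be a Steiner symmetral of
$K$. Then $s(K)\le s(K^\sharp)$. Consequently, every body satisfies
\[
S(K)\le s_\infty|K|,
\]
with equality for ellipses.
\end{theorem}

\begin{proof}
We may take the direction to be vertical. By continuity, we may assume that $K$
is a zonogon without vertical edges, which projects onto $[0,w]$. Let
$\varphi(t)$ be the slope of its lower boundary above $t$. This is a
non-decreasing step function. By central symmetry, the upper boundary has slope
$\varphi(w-t)$. The vertical section above $t$ thus has length
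\[
L(t)=\int_0^t\bigl(\varphi(w-u)-\varphi(u)\bigr)\,du .
\]
Let $K'$ be the mirror image of $K$ in the horizontal axis. Its lower boundary
has slope $-\varphi(w-t)$, and $S(K')=S(K)$.

Divide $[0,w]$ into intervals, of lengths $a_1,a_2,\dots$, on which both
$\varphi(t)$ and $-\varphi(w-t)$ are constant. The pieces of the two lower
boundaries above these intervals are generators $g_i$ of $K$ and $g_i'$ of $K'$
as in Lemma~\ref{layer}. The lower boundary of $K''$ has slope
\[
\tfrac12\bigl(\varphi(t)-\varphi(w-t)\bigr)=-\tfrac12L'(t),
\]
and its upper boundary has slope $\frac12L'(t)$. Hence $K''=K^\sharp$ up to
translation, and Lemma~\ref{layer} gives $S(K^\sharp)\ge S(K)$. The areas are
equal. The second assertion follows from Theorem~\ref{round} and the continuity
of $S$.
\end{proof}

\noindent {\bf Remark.}
Subdividing the edges splits a family of de Bruijn lines into subfamilies, which
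are parallel in one layer and cross in the next. Symmetrization therefore
increases the number of edge directions in general. This is why all
codimensions have to be treated together.
\vspace{1ex}

We now turn to boundaries which are not flat. Fix $n$, unit vectors $e_j$ at the
angles $\pi j/n$ for $0\le j<n$, and positive integers $a_j$. Put
$\Omega=\sum_j[0,a_je_j]$, and let $Z_k$ be the number of tilings of $k\Omega$
by unit rhombi with these edge directions. Each tiling has
$k^2\sum_{i<j}a_ia_j$ tiles.

The \emph{height function} $H:k\Omega\to\mathbb R^n$ of a tiling is continuous,
affine on tiles, zero at $0$, and increases by the $j$th basis vector along each
edge $e_j$. Its Lipschitz constant is bounded in terms of $n$. The level sets
$H_j\in\mathbb Z+\frac12$ are the de Bruijn lines. They are Lipschitz graphs
over the axis orthogonal to $e_j$.

Let $\mathcal H$ be the set of uniform limits, along sequences $k\to\infty$, of
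rescaled height functions $k^{-1}H(k\,\cdot)$. For $h\in\mathcal H$ and almost
every $z$, define $g_j$ by $dh_j(z)=\det(g_j,\cdot)$, and put
$K_h(z)=\sum_j[0,g_j]$.

\begin{theorem}[Variational principle]\label{variational}
For every $n$ and all side lengths $a_j$,
\[
\lim_{k\to\infty}k^{-2}\log Z_k=\max_{h\in\mathcal H}\int_\Omega S(K_h(z))\,dz
\le s_\infty\sum_{i<j}a_ia_j .
\]
\end{theorem}

\begin{proof}
Fix $h\in\mathcal H$ and $\varepsilon>0$. Let $z$ be an interior point where $h$
is differentiable. For every sufficiently small disc $W$ centred at $z$, the
following holds. If tilings of $k\Omega$ have rescaled heights converging to
$h$, the diagrams $M$ cut out by $kW$ satisfy
\begin{equation}\label{local}
\limsup_{k\to\infty}\Bigl(
\bigl|k^{-2}\log Z(M)-|W|S(K_h(z))\bigr|
+\bigl|k^{-2}\ell(M)-|W|\,|K_h(z)|\bigr|\Bigr)\le\varepsilon|W|.
\end{equation}
Otherwise we could choose radii $\rho\to0$, and for each of them a violating
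tiling with $k$ so large that $R=k\rho\to\infty$ and the heights on $kW$ are
within $o(R)$ of the affine approximation. This contradicts Lemma~\ref{bent} and
Theorem~\ref{entropy}.

By the theorems of Rademacher, Lebesgue and Vitali, there are finitely many
disjoint closed discs $W_1,\dots,W_p$ of this kind in the interior of $\Omega$,
covering all but area $\varepsilon$, on each of which the averages of $S(K_h)$
and $|K_h|$ are within $\varepsilon$ of their values at the centre. For large
$k$, the diagrams $M_j$ cut out by $kW_j$ then satisfy
\begin{equation}\label{sums}
k^{-2}\sum_j\log Z(M_j)=\int_\Omega S(K_h)+O(\varepsilon),\qquad
k^{-2}\sum_j\ell(M_j)=\int_\Omega|K_h|+O(\varepsilon).
\end{equation}
Since $\sum_j\ell(M_j)$ is at most the number of tiles, we obtain
$\int|K_h|\le\sum_{i<j}a_ia_j$. With Theorem~\ref{steiner}, this proves the
inequality in the statement.

For the lower bound, we note that $h$ is a limit along all integers $k$. Indeed,
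subdividing every rhombus into $q^2$ congruent ones turns a tiling of
$k_0\Omega$ into a tiling of $qk_0\Omega$ with the same rescaled height. The
intermediate sizes are reached by attaching $O(k_0)$ strips of tiles along the
boundary. A diagonal argument gives the assertion. Now Lemma~\ref{glue} and
(\ref{sums}) yield
\[
\liminf_{k\to\infty}k^{-2}\log Z_k\ge\int_\Omega S(K_h)
\qquad\mbox{for every }h\in\mathcal H.
\]

For the upper bound, consider a subsequence which realizes the upper limit. The
rescaled heights lie in a compact set of continuous functions. Cover it by
finitely many balls, whose radius tends to zero sufficiently slowly with $k$,
and choose the ball containing most tilings. Along a further subsequence, we
obtain sets $\mathcal T_k$ of $Z_ke^{-o(k^2)}$ tilings whose rescaled heights
converge uniformly to a single $h\in\mathcal H$. Choose discs for this $h$.
Then (\ref{sums}) holds uniformly on $\mathcal T_k$.

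A tiling is determined by three pieces of data. The first is the set of tiles
meeting the connected open set $k(\mbox{int}\,\Omega\setminus\bigcup_jW_j)$.
There are $O(\varepsilon k^2)$ such tiles for large $k$. They can be explored
from a boundary edge, with at most $n$ possibilities across each new edge. This
gives $e^{O(\varepsilon k^2)}$ choices, and fixes the ends on the circles
$\partial(kW_j)$. The second is the pairing of these ends into diagrams $M_j$,
with $e^{O(k\log k)}$ choices. The third is a filling of each $M_j$. By
(\ref{sums}),
\[
k^{-2}\log\#\mathcal T_k\le\int_\Omega S(K_h)+O(\varepsilon).
\]
Letting $\varepsilon\to0$ shows that the limit exists and that this $h$ attains
the maximum.
\end{proof}

\section{Applications to random tilings}

We first keep the number $n\ge4$ of edge directions fixed. Identify
$\mathbb R^2$ with $\mathbb C$ and put $\zeta=e^{\imath\pi/n}$. The edge
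$\zeta^j$ has the conjugate $\zeta^{3j}$. For a real $2\times2$ matrix $E$, the
state with \emph{phason strain} $E$ is given by
\[
g_j=\zeta^j+E\zeta^{3j},\qquad K_E=\sum_{j=0}^{n-1}[0,g_j].
\]
Note that $g_{j+n}=-g_j$. The rhombus spanned by $\zeta^i$ and $\zeta^j$ occurs
in proportion to $\det(g_i,g_j)$. We call $E$ \emph{admissible} if these numbers
are positive for $0\le i<j<n$. The \emph{composition} of the state is the list
of relative frequencies of the congruence classes of rhombi.

For $n=4$, the matrix $E$ is the phason strain of the Ammann--Beenker random
tiling. Every uniform state in which all six rhombi occur is of this form, up to
a linear map. For $n=5$, it is the usual phason strain of the Penrose random
tiling, the fifth height coordinate having zero slope.

\begin{theorem}[First random tiling hypothesis]\label{first}
Let $n\ge4$. If $E$ is admissible and has the same composition as the unstrained
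state, then $s(K_E)\le s(K_0)$.
\end{theorem}

\begin{proof}
Rotating the generators by $\zeta^{-1}$ and shifting their index replaces $E$ by
$\tau E=\zeta^{-1}E\zeta^3$. If we write $Ez=\alpha z+\beta\bar z$, then $\tau$
multiplies $\alpha$ by $\zeta^2$ and $\beta$ by $\zeta^{-4}$. Hence
\begin{equation}\label{orbit}
\tau^n=\mbox{id},\qquad \sum_{m=0}^{n-1}\tau^mE=0 .
\end{equation}
For $1\le k\le n/2$, the density of rhombi with angle $\pi k/n$ is
$P_k=\sum_{j=0}^{n-1}\det(g_j,g_{j+k})$, or half of this if $k=n/2$. The sum is
invariant under $\tau$, so its part linear in $E$ vanishes by (\ref{orbit}).
Thus
\[
P_k=n\sin\frac{\pi k}n\,
\Bigl(1+\bigl(3-4\sin^2\tfrac{\pi k}n\bigr)\det E\Bigr).
\]
The coefficients of $\det E$ in the bracket differ for $k=1$ and $k=2$. So the
composition is unchanged exactly when $\det E=0$, and then $|K_E|=|K_0|$.

Put $\Phi(E)=S(K_0)-S(K_E)$ on the open set of admissible strains. This function
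is continuous and invariant under $\tau$. We claim that it is rank-one convex.
On a segment in a rank-one direction, all $g_j$ move parallel to one vector,
which we take to be vertical. Each $\det(g_i,g_j)$ is affine along the segment,
so the segment is admissible if its endpoints are. By continuity, we may
translate the segment slightly and assume that no $g_j$ is vertical. The $n$
vectors among $\pm g_j$ with positive horizontal component then have constant
horizontal components and a constant order of slopes. Lemma~\ref{layer} gives
midpoint convexity, and the claim follows.

Being bounded and convex in each matrix entry near $0$, the function $\Phi$ is
Lipschitz there. Hence
\[
f(E)=\limsup_{t\downarrow0}\Phi(tE)/t
\]
is finite on $\mathbb R^{2\times2}$. It is positively homogeneous, rank-one
convex and invariant under $\tau$. By Theorem~\ref{KK}, it has a linear
minorant. Averaging over $\tau$ and using (\ref{orbit}), we get $f\ge0$.
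Finally, if $E$ is admissible and $\det E=0$, then $t\mapsto\Phi(tE)$ is convex
on $[0,1]$ and vanishes at $0$. Therefore $\Phi(E)\ge f(E)\ge0$.
\end{proof}

We next let the order of symmetry grow. Let $s_n$ be the value of $s$ at the
regular $2n$-gon, which is the entropy per tile at zero strain. Let $\bar s_n$
be the entropy per tile for tilings of a large regular $2n$-gon with fixed
boundary. It exists by Theorem~\ref{variational}.

\begin{theorem}[Entropy at circular symmetry]\label{knuth}
We have
\[
\lim_{N\to\infty}\frac{\log A_N}{\binom N2}=s_\infty .
\]
Moreover, with an absolute constant $C$, both $s_\infty-s_n$ and
$s_\infty-\bar s_n$ lie between $0$ and $C\log n/n$, for all $n\ge2$.
\end{theorem}

\begin{proof}
The number $A_N$ counts the fillings of the diagram in which all $N$ chords
cross. The diagram of the regular $2n$-gon of side $k$ has $n$ bundles of $k$
chords, and two chords cross exactly when they belong to different bundles. For
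$N=nk$, the two diagrams differ by $n\binom k2\le N^2/(2n)$ moves. Other values
of $N$ are reached by removing fewer than $n$ chords. By Lemma~\ref{moves}, all
limit points of $\log A_N/\binom N2$ are therefore within $O(\log n/n)$ of
$\bar s_n$. As $\bar s_n\le s_\infty$ by Theorem~\ref{variational}, the upper
limit is at most $s_\infty$.

For the lower bound, fix an equidistributed sequence of great circles on the
sphere, in general position. On a closed hemisphere, the first $N$ of them fill
the diagram in which all chords cross. For a cap $W$ inside the hemisphere, let
$M_N(W)$ be the diagram that it cuts out. Given $\varepsilon>0$, all sufficiently
small caps satisfy
\begin{equation}\label{cap}
\liminf_{N\to\infty}\frac{\log Z(M_N(W))}{\ell(M_N(W))}\ge s_\infty-\varepsilon .
\end{equation}
To see this, project $W$ from the centre of the sphere onto the tangent plane at
its midpoint, and rescale the image to the unit disc. Great circles become
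straight lines. As the cap shrinks, the law of a uniform great circle,
conditioned to meet $W$, converges to $m_K$ for a disc $K$ of suitable size. If
(\ref{cap}) failed for caps of radius tending to zero, we could choose a
sufficiently large violating $N$ for each of them. This would give diagrams of
shape $m_K$, with $R$ equal to the number of chords, contradicting
Theorem~\ref{entropy}.

By Vitali's theorem, finitely many disjoint caps satisfying (\ref{cap}) cover a
fraction at least $1-\varepsilon$ of the hemisphere. The crossing point of two
independent uniform great circles is uniformly distributed on the hemisphere.
So these caps contain at least $(1-\varepsilon-o(1))\binom N2$ crossings.
Lemma~\ref{glue} gives
\[
\liminf_{N\to\infty}\frac{\log A_N}{\binom N2}\ge
(1-\varepsilon)(s_\infty-\varepsilon).
\]
This proves the first assertion, and with it the estimate for $\bar s_n$.

Finally, $s_n\le s_\infty$ by Theorem~\ref{steiner}. Take diagrams of shape
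$m_{B_1}$ in the unit disc. Rotate each chord about the centre, by at most
$\pi/(2n)$, until its direction is a multiple of $\pi/n$. The new diagrams have
shape $m_K$, where $K$ is the regular $2n$-gon of perimeter $2\pi$. Two ends can
change their order only if they were within an angle $\pi/n$ of each other, so
$O(R^2/n)$ moves suffice. Lemma~\ref{moves} gives
$|S(K)-S(B_1)|=O(\log n/n)$. Since $|K|=\pi+O(n^{-2})$, the estimate for $s_n$
follows.
\end{proof}

\noindent {\bf Remark.}
Theorems~\ref{steiner} and \ref{knuth} show that no uniform strain, of any
composition and with any number of edge directions, improves on $s_n$ by more
than $O(\log n/n)$. They also identify Knuth's constant:
\[
\lim_{N\to\infty}\frac{\log_2A_N}{N^2}=\frac1{2\log2}\,\sup_Ks(K).
\]
A lower bound for the entropy of any one homogeneous tiling is therefore a lower
bound for this constant, with no loss from frozen regions at the boundary. The
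numerical estimate of Widom et al.~(2005) suggests a value near $0.41$.
\vspace{1ex}

Several questions remain open. Our inequalities are not shown to be strict. It
would be of interest to know whether ellipses are the only maximizers of $s$,
which would be a step towards a limit shape for uniformly random pseudoline
arrangements. Theorem~\ref{first} compares uniform strains. It does not exclude
a separation into phases with opposite signs of $\det E$, nor does it give the
quadratic maximum asserted by Henley's second hypothesis. Such quantitative
information seems necessary to decide whether the averaged distribution of the
Ammann--Beenker random tiling widens logarithmically. In three dimensions, where
Richard~(2003) asks for a proof of finite width, the corresponding localization
problem is difficult already for scalar heights; see Adhikari, Gheissari and
Peled~(2026) for recent progress. Our symmetrization uses the linear order of
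the slopes of lines, and we do not know a substitute for it that would apply to
icosahedral tilings.

\end{document}
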